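\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}[section]

\newcommand{\T}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}

\title{Smoothing of measures by the $Q$-curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the flow $\partial_tg=-2Q_gg$ on a closed manifold of even dimension $n$ whose critical GJMS operator is nonnegative and vanishes only on constants. We prove that every nonzero nonatomic measure is the initial volume measure of exactly one smooth solution, and we classify all solutions by their initial measures. We also find the sharp time after which a concentrated mass is smoothed out. For $n=2$ the flow is the Ricci flow, and such results are due to Guedj--Zeriahi, Di Nezza--Lu, Topping--Yin and Peachey--Topping. For $n\geq4$ there is no maximum principle, and we use instead a comparison with a discrete equation on a tree.
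\end{abstract}

\section{The initial value problem and the main theorems}

Let $(M,g_0)$ be a closed connected Riemannian manifold of even dimension $n$. This article is about the equation
\begin{equation}\label{flow}
\partial_tg=-2Q_g\,g
\end{equation}
for metrics $g=e^{2w}g_0$. Here $Q_g=e^{-nw}(Pw+Q_0)$ is the $Q$-curvature of $g$, and $P=(-\Delta)^{n/2}+\dots$ is the critical GJMS operator of $g_0$, which is self-adjoint and annihilates constants. In terms of the volume density $\rho=e^{nw}$, the flow is a logarithmic diffusion equation of order $n$:
\begin{equation}\label{eq}
\partial_t\rho+P\log\rho+nQ_0=0.
\end{equation}
Throughout we assume that
\begin{equation}\label{H}
P\geq0,\qquad \ker P=\mathbb{R}.
\end{equation}
This condition is conformally invariant, and it holds for instance on round spheres and flat tori. We set
$$\kappa:=\int_MQ_0\,dV_{g_0},\qquad \gamma_n:=\frac{(n-1)!}{2}|S^n|.$$
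No assumption is made on $\kappa$. Unless called signed, measures are nonnegative finite Borel measures, and $\wto$ denotes their weak convergence.

\begin{defn}
A solution on $(0,T)$ is a smooth positive function $\rho$ on $M\times(0,T)$ satisfying \eqref{eq}. It has initial measure $\mu$ if $\rho(t)\,dV_{g_0}\wto\mu$ as $t\downarrow0$. A measure is nonatomic if every point has measure zero.
\end{defn}

A solution with initial measure $\mu$ has volume $V(t)=\mu(M)-n\kappa t$. Hence it cannot exist beyond the time
$$T_\mu:=\frac{\mu(M)}{n\kappa}\quad\text{if }\kappa>0,\qquad T_\mu:=\infty\quad\text{if }\kappa\leq0.$$

The flow was introduced by S. Brendle, in its volume-preserving form.

\medskip
\noindent\textbf{Theorem A (\cite{Bre}).} \emph{Assume \eqref{H} and $\kappa<2\gamma_n$. For every smooth initial metric the flow $\partial_tg=-(Q_g-\overline{Q}_g)g$, where $\overline Q_g$ is the mean of $Q_g$, exists for all time and converges to a metric of constant $Q$-curvature.}
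\medskip

Larger values of $\kappa$ were considered in \cite{MS,CX,FR,NZ,BL}, always for smooth initial metrics. For surfaces, P. Topping and H. Yin \cite{TY2} asked which \emph{measures} can be taken as initial data, and whether the measure determines the flow. On closed surfaces the answer is as follows.

\medskip
\noindent\textbf{Theorem B (\cite{GZ,DL,TY2,TY3,PT}).} \emph{Let $n=2$. Every nonzero nonatomic measure $\mu$ is the initial measure of exactly one solution on $(0,T_\mu)$. Every solution has an initial measure, and this measure is nonatomic.}
\medskip

The papers \cite{TY2,TY3,PT} treat noncompact surfaces as well. The theory rests on the comparison principle and on its consequence $\partial_t\rho\leq\rho/t$, the Aronson--B\'enilan inequality. For $n\geq4$ there is no comparison principle. Rough data for other geometric flows of higher order have been treated by perturbation, see \cite{KL,HZ}. That approach does not reach measures, since the coefficient $\rho^{-1}$ in the linearization of \eqref{eq} is then bounded neither above nor below. To our knowledge existence, uniqueness and the description of initial traces were all open for $n\geq4$. We prove all three.

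\begin{thm}\label{main}
Let $n$ be even and assume \eqref{H}.
\begin{itemize}
\item[(i)] For every nonzero nonatomic measure $\mu$ there is a solution on $(0,T_\mu)$ with initial measure $\mu$. Any solution with initial measure $\mu$ is a restriction of this one.
\item[(ii)] If $\mu_i\wto\mu$ and all these measures are nonzero and nonatomic, then the corresponding solutions converge in $C^\infty_{loc}(M\times(0,T_\mu))$.
\item[(iii)] Every solution on an interval $(0,T)$ has an initial measure, and this measure is nonatomic. If it is zero, then $\kappa<0$ and $g(t)=t^{2/n}g_*$, where $g_*$ is the unique conformal metric with $Q$-curvature $-1/n$.
\end{itemize}
\end{thm}

Thus the flow gives a canonical smoothing of nonatomic measures. It depends only on the conformal class, so it commutes with conformal diffeomorphisms. The measure may be singular, may vanish on open sets and may have infinite logarithmic energy. If $\kappa<2\gamma_n$, then by Theorem A the solution, rescaled to unit volume, converges to a metric of constant $Q$-curvature as $t\uparrow T_\mu$.

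Theorem \ref{main} comes from two estimates for smooth solutions. Their constants depend on a number $\Lambda\geq1$ such that
\begin{equation}\label{adm}
0<t\leq\Lambda,\qquad \Lambda^{-1}\leq\mu(M)-n\kappa\tau\leq\Lambda\quad\text{for }0\leq\tau\leq t.
\end{equation}
The first says that the time needed to spread a concentrated mass $m$ is exactly $m/(n\gamma_n)$. For $n=2$ this is the sharp delay $m/(4\pi)$ of the Ricci flow, see \cite{TY1}. We identify densities with measures.

\begin{thm}\label{sharp}
\begin{itemize}
\item[(i)] Let $\rho$ be the solution with smooth positive initial density $\mu$. Suppose that every geodesic ball of radius $r$ has $\mu$-measure at most $m$, and let $t_0>m/(n\gamma_n)$. Then for every $t\geq t_0$ satisfying \eqref{adm} and every $j\geq 0$,
$$\|\log\rho(t)\|_{C^j(M)}\leq C(M,g_0,\Lambda,r,m,t_0,j).$$
\item[(ii)] Let $\rho_i$ be the solutions with smooth positive initial densities $\mu_i\wto\mu$. If $\mu$ has an atom of mass $m$ and $0<t<\min\{m/(n\gamma_n),T_\mu\}$, then $\|\rho_i(t)\|_{L^p}\to\infty$ for every $p>1$.
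\end{itemize}
\end{thm}

The second estimate compares the flow with a single implicit Euler step. Let $J_t\mu$ be the positive solution $J$ of the Liouville equation
\begin{equation}\label{ell}
J+t\,(P\log J+nQ_0)=\mu,
\end{equation}
see Lemma \ref{J} below.

\begin{thm}\label{key}
Let $\ve=1/(20n+30)$. There is $C=C(M,g_0,\Lambda)$ with the following property. If $\rho$ is the solution with smooth positive initial density $\mu$ and \eqref{adm} holds, then
\begin{equation}\label{key1}
\|\rho(t)-J_t\mu\|_{H^{-n/2}}\leq Ct^\ve,
\end{equation}
and for every $\varphi\in C^\infty(M)$
\begin{equation}\label{key2}
\Big|\int_M\varphi\,(\rho(t)-\mu)\,dV_{g_0}\Big|\leq Ct^\ve\|\varphi\|_{C^{n/2}}.
\end{equation}
\end{thm}

The point is that $C$ depends on $\mu$ only through its mass, although $\rho(t)$ and $J_t\mu$ can each be arbitrarily large in $H^{-n/2}$. Now $\log J_t\mu$ is a logarithmic potential plus a constant, so it is controlled by the exponential integrability argument of Br\'ezis and Merle \cite{BM}. Estimate \eqref{key1} transfers this control to the flow.

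To prove Theorem \ref{key} we build, for each time interval $[s,2s]$, a tree with $O(1/s)$ branches that follows the concentration of $\mu$. The analogue of \eqref{ell} on the tree does obey a maximum principle. We show that its solution, transplanted to $M$, nearly solves both \eqref{eq} and \eqref{ell}, with errors that are summable over dyadic $s$.

Several ingredients are classical. Treating a diffusion equation as a monotone flow in a negative Sobolev space goes back to Br\'ezis \cite{Bz}. The inequality $w\leq v+1$ in Lemma \ref{disc} is an elliptic form of the estimates of \cite{AB,BC}. Logarithmic kernels are compared with kernels on trees in the theory of multiplicative chaos \cite{Ka}, and we shift the dyadic grid at random as in \cite{NTV}.

\section{Logarithmic potentials, smooth data and the elliptic problem}

We scale $g_0$ to have volume one, write $dx$ for its volume measure, and set
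$$\bar f=\int_Mf\,dx,\qquad q=nQ_0,\qquad k=n\kappa,\qquad\gamma=\gamma_n.$$
Fix a smooth embedding $M\subset(\frac12,1)^d$ with $d=2n+1$ and with diameter at most $1$. The Euclidean distance $|x-y|$ is comparable to the Riemannian one. For $x\in M$ let $B(x,r)=\{y\in M:|x-y|\leq r\}$. Its volume $|B(x,r)|$ is comparable to $r^n$ for $r\leq1$.

Let $G$ be the symmetric Green function of $P$, so that $PGf=f-\bar f$ and $\overline{Gf}=0$. It is smooth off the diagonal and satisfies (see \cite{CY} for $n=4$ and \cite{Nd} in general)
\begin{equation}\label{G1}
\Big|G(x,y)-\frac1\gamma\log\frac1{|x-y|}\Big|\leq C,\qquad|\nabla_xG(x,y)|\leq\frac C{|x-y|}.
\end{equation}
It follows that
\begin{equation}\label{G2}
|G(x,y)-G(x',y)|\leq C\frac{|x-x'|}{\min\{|x-y|,|x'-y|\}}.
\end{equation}
Indeed, one uses the gradient bound when the quotient is small, and the first bound otherwise.

For smooth $\varphi$ and for $f\in L^p$ with $p>1$, put
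$$[\varphi]^2=\int_M\varphi P\varphi\,dx,\qquad\|f\|^2=\int_MfGf\,dx.$$
By \eqref{H} these seminorms are equivalent to $\|\varphi-\bar\varphi\|_{H^{n/2}}$ and $\|f-\bar f\|_{H^{-n/2}}$. Moreover
\begin{equation}\label{dual}
\|f\|\leq C_p\|f\|_{L^p},\qquad\Big|\int_M(f-\bar f)\varphi\,dx\Big|\leq\|f\|\,[\varphi].
\end{equation}
We write $\Ent(f)=\int_Mf\log f\,dx$.

The next lemma is the Jensen argument of \cite[Theorem 1]{BM}. For its use with logarithmic potentials in higher dimension see \cite{Lin}, \cite[Section 8]{Bre} and \cite[proof of Theorem 1.1]{Hy}.

\begin{lem}\label{BMlem}
Let $\nu$ be a measure, $B=B(z,r)$ with $r\leq1$, and $b>0$ with $b\,\nu(B)\leq\theta<n$. Then
$$\int_B\exp\Big(b\int_B\log^+\frac r{|x-y|}\,d\nu(y)\Big)dx\leq C_\theta r^n.$$
Consequently $\int_{B(z,r/2)}e^{b\gamma G\nu}dx$ is bounded in terms of $\theta$, $b$, $r$ and an upper bound for $\nu(M)$.
\end{lem}

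\begin{proof}
We may assume $\nu(B)>0$. By Jensen's inequality the integral is at most
$$\frac1{\nu(B)}\int_B\int_B\max\Big\{1,\frac r{|x-y|}\Big\}^{\theta}dx\,d\nu(y)\leq C_\theta r^n.$$
The second claim follows from \eqref{G1}.
\end{proof}

If $\rho_1,\rho_2$ are solutions with the same volume, then
\begin{equation}\label{contr}
\frac12\frac d{dt}\|\rho_1-\rho_2\|^2=-\int_M(\rho_1-\rho_2)(\log\rho_1-\log\rho_2)\,dx\leq0.
\end{equation}
The same seminorm controls regularity. The following proposition is proved in the Appendix.

\begin{prop}\label{reg}
Let $\rho$ be a smooth positive solution of \eqref{eq} on $M\times[0,T]$. Assume that $T\leq\Lambda$, $\Lambda^{-1}\leq V\leq\Lambda$ on $[0,T]$, and $\|\rho(0)\|\leq\Lambda$. Then for $0<\tau\leq t\leq T$ and $j\geq 0$,
$$\|\log\rho(t)\|_{C^j(M)}\leq C(M,g_0,\Lambda,\tau,j).$$
\end{prop}

The function $u=\log\rho$ solves the quasilinear parabolic equation $u_t=-e^{-u}(Pu+q)$, which has a short-time solution for smooth data \cite{MM}. By \eqref{contr} and Proposition \ref{reg}, a smooth positive density $\mu$ therefore determines a unique smooth solution on $[0,T_\mu)$. These are the solutions in Theorems \ref{sharp} and \ref{key}.

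\begin{lem}\label{J}
Let $t>0$. For every smooth $\mu\geq0$ with $\mu(M)>kt$, equation \eqref{ell} has a unique smooth positive solution $J_t\mu$. Moreover, the following hold.
\begin{itemize}
\item[(i)] If $\mu$ is smooth and positive, then $\|J_t\mu-\mu\|\to0$ as $t\downarrow0$.
\item[(ii)] If \eqref{adm} holds and $\mu(B(x,r))\leq m<n\gamma t$ for all $x$, then $\|J_t\mu\|_{L^p}\leq C$. Here $p>1$ and $C$ depend only on $M,g_0,\Lambda,r,m,t$.
\item[(iii)] Let $\mu_i,\mu_i'$ be smooth positive densities with $\mu_i(M)=\mu_i'(M)$, both converging weakly to a nonzero nonatomic measure $\mu$. If $t<T_\mu$, then $\|J_t\mu_i-J_t\mu_i'\|\to0$.
\item[(iv)] Let $\mu_i\wto\mu$ with $\mu_i$ smooth and positive. If $t<T_\mu$ and $\mu(\{x_0\})>n\gamma t$ for some $x_0$, then $\|J_t\mu_i\|\to\infty$.
\end{itemize}
\end{lem}

\begin{proof}
The functional $\frac t2[v]^2+\int e^v-\int(\mu-tq)v$ is strictly convex on $H^{n/2}$. It is coercive because $\int(\mu-tq)>0$. Its minimizer $v$ is smooth by the Trudinger inequality and elliptic regularity, and $J=J_t\mu=e^v$. With $c=\bar v$ we have
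\begin{equation}\label{rep}
\log J=\frac1tG(\mu-J)-Gq+c,\qquad c\leq\log(\mu(M)-kt).
\end{equation}
Since $G$ is bounded below, under \eqref{adm} this gives
\begin{equation}\label{up}
J\leq C(\Lambda,t)\,e^c\,e^{G\mu/t}.
\end{equation}

(i) Let $\mu_t=(1-kt/\mu(M))\mu$, which has the same mass as $J$. Then $J-\mu_t+tP(\log J-\log\mu_t)=O(t)$ uniformly on $M$. Testing with $G(J-\mu_t)$ gives $\|J-\mu_t\|=O(t)$.

(ii) Choose $p>1$ with $pm<n\gamma t$. Apply Lemma \ref{BMlem} with $b=p/(\gamma t)$ to \eqref{up}.

(iii) By compactness of $M$,
\begin{equation}\label{unif}
\text{for each $m>0$ there is $r>0$ with }\sup_x\mu_i(B(x,r))\leq m\text{ for large $i$},
\end{equation}
and likewise for $\mu_i'$. By (ii), $f_i=J_t\mu_i-J_t\mu'_i$ is bounded in some $L^p$ with $p>1$. Hence $(Gf_i)$ is precompact in $C(M)$. Subtracting the two equations and testing with $Gf_i$, we get $\|f_i\|^2\leq\int(\mu_i-\mu_i')Gf_i\to0$.

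(iv) Suppose that $\|J_i\|$ is bounded along a subsequence, where $J_i=J_t\mu_i$. We may assume $J_i\wto\nu$, and then $\nu\ne0$. As $G$ is lower semicontinuous and bounded below, $\iint G\,d\nu\,d\nu<\infty$. So $\nu$ is nonatomic.

Let $c_i$ be the constants in \eqref{rep}. If $c_i\to-\infty$ along a subsequence, then by \eqref{up} and Lemma \ref{BMlem} the measure $\nu$ vanishes near every $x$ with $\mu(\{x\})<n\gamma t$. Then $\nu$ has finite support, which is impossible. Thus $(c_i)$ is bounded.

By Jensen's inequality the mean of $\log J_i$ over $B(x_0,r)$ is at most $n\log\frac1r+C$. Let $G_r(y)$ be the mean of $G(\cdot,y)$ over this ball. It is continuous in $y$, so \eqref{rep} gives in the limit
$$\frac1t\int_MG_r\,d(\mu-\nu)\leq n\log\frac1r+C.$$
By \eqref{G1}, as $r\to0$ the function $G_r/\log\frac1r$ stays bounded and converges pointwise to $\gamma^{-1}\one_{\{x_0\}}$. Hence $\mu(\{x_0\})\leq n\gamma t$, a contradiction.
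\end{proof}

\section{Comparison with a tree and proof of Theorem \ref{key}}

In this section $\mu$ is a smooth positive density, \eqref{adm} holds, and $0<s\leq t/2$. Constants depend only on $M$, $g_0$ and $\Lambda$. We set
$$N=\frac{C_0}s,\qquad L=\log N,\qquad\eta=\frac1{d+2}=10\ve.$$
Here $C_0\geq e\Lambda$ is a large constant. Since $N\geq C_0/\Lambda$, we can and do assume that $N$ exceeds finitely many thresholds depending only on $M$, $g_0$ and $\Lambda$.

\subsection{A tree adapted to the initial measure}

Let $r(x)>0$ be the least radius with $\mu(B(x,r(x)))\geq1/N$. We select balls $B(z,r(z))$ one after another. At each step we consider those disjoint from all the balls already selected, and we take one whose radius is at most twice the infimum of their radii. The process stops after at most $\Lambda N\leq N^2$ steps. Let $X$ be the set of selected centres.

For any $x$, the first selected ball that meets $B(x,r(x))$ has radius at most $2r(x)$. Hence $\dist(x,X)\leq3r(x)$. Put
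$$\delta(x)=\max\{\dist(x,X),2^{-j_*}\}.$$
This function is $1$-Lipschitz. Since $\mu$ is bounded, we can fix the integer $j_*\geq1$ so large that
\begin{equation}\label{small}
\mu(B(x,\delta(x)/4))\leq1/N\qquad\text{for all }x\in M.
\end{equation}
No constant will depend on $j_*$.

For $a\in[0,\frac12]^d$ the cube $O=a+[0,1)^d$ contains $M$. Its dyadic subcubes of generation $j$ have side $2^{-j}$. We choose $a$ so that
\begin{equation}\label{sep}
|z-z'|>N^{-5}2^{-j}\quad\text{if $z,z'\in X$ lie in different cubes of generation $j$.}
\end{equation}
To see that this is possible, take $a$ uniformly at random. For a given pair $z\neq z'$ it suffices to check the largest $j\geq1$ with $2^j|z-z'|\leq N^{-5}$, if there is one. The pair is separated at that generation with probability at most $dN^{-5}$, and there are at most $N^4$ pairs.

Let $\T$ be the finite tree of dyadic cubes of generation at most $j_*$ that meet $X$. Its root is $O$. A cube $R\in\T$ has generation $j(R)$, side $\ell_R=2^{-j(R)}$, at most $2^d$ children, and a parent $R^+$ if $R\neq O$. We write $R\wedge R'$ for the smallest cube of $\T$ containing $R$ and $R'$.

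For $x\in M$ let $j$ be the integer with $2^{-j-1}<\delta(x)\leq2^{-j}$. Let $\pi(x)\in\T$ be the cube of generation $j$ that contains the point of $X$ nearest to $x$, ties being broken by a fixed ordering of $X$. Define
$$E_R=\pi^{-1}(R),\qquad W_R=\{x\in M:\dist(x,X\cap R)\leq\ell_R,\ \delta(x)\geq N^{-2}\ell_R\}.$$

\begin{lem}\label{geo}
For all $R,S\in\T$ and $x\in M$ the following hold.
\begin{itemize}
\item[(i)] $E_R\subset W_R$, $\delta\leq\ell_R$ on $W_R$, and $C^{-1}\ell_R^n\leq|W_R|\leq C\ell_R^n$.
\item[(ii)] The ball $B(x,\delta(x)/8)$ meets at most $CL$ of the sets $W_R$, and these have $\ell_R\geq\delta(x)/2$.
\item[(iii)] $\mu(E_R)\leq C/N$.
\item[(iv)] $\sum_{R\subset S}\ell_R^n\leq CL\,\ell_S^n$.
\end{itemize}
\end{lem}

\begin{proof}
In (i) only the lower bound needs an argument. The set $\{\delta<N^{-2}\ell_R\}$ has volume at most $CN^2(N^{-2}\ell_R)^n$. This is a small fraction of the volume of a ball of radius $\ell_R$.

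If $W_R$ meets the ball in (ii), then $\delta(x)/2\leq\ell_R\leq2N^2\delta(x)$ and $\dist(x,R)\leq2\ell_R$. This leaves $CL$ generations and $C$ cubes in each.

On $E_R$ we have $\delta>\ell_R/2$. So $E_R$ is covered by $C$ of the balls in \eqref{small}, which gives (iii).

Finally, $S$ contains at most $\min\{C2^{ni},N^2\}$ cubes of $\T$ of generation $j(S)+i$, because each of them meets both $M$ and $X$. Summing over $i$ gives (iv).
\end{proof}

We shall compare $M$ and $\T$ on the set of labelled points
$$\Omega=\{(x,R):R\in\T,\ x\in W_R\}.$$
For a signed measure $\beta$ on $\Omega$, let $\beta_M$ and $\beta_\T$ be its marginals, and let
$$\beta[S]=\beta(\{(x,R):R\subset S\}).$$
A density $f$ on $M$ lifts to the measure $\hat f$ on $\Omega$, its image under $x\mapsto(x,\pi(x))$. A function $c$ on $\T$ lifts to the signed measure $\check c$ that spreads the mass $c_R$ uniformly over $W_R\times\{R\}$. Thus $\check c_M=\sum_Rc_R|W_R|^{-1}\one_{W_R}$.

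Let $\alpha=\gamma^{-1}\log2$. For $(x,R),(y,R')\in\Omega$ with $x\neq y$ we split the Green function as
\begin{equation}\label{split}
G(x,y)=\Gamma(R,R')+\frac1\gamma\vartheta(x,y)+K(x,R;y,R'),
\end{equation}
where
$$\Gamma(R,R')=\alpha\,j(R\wedge R'),\qquad\vartheta(x,y)=\log^+\frac{\delta(x)}{8|x-y|},$$
and $K$ is the remainder. We write $\Theta\nu(x)=\int\vartheta(x,y)\,d\nu(y)$.

\begin{lem}\label{ker}
For $(x,R),(y,R')\in\Omega$ we have
\begin{equation}\label{dist}
N^{-8}\ell_{R\wedge R'}\leq|x-y|+\delta(x)\leq C\ell_{R\wedge R'},\qquad -C\leq K\leq CL.
\end{equation}
For every $R\in\T$ and every function $c$ on $\T$ we have
\begin{equation}\label{loc}
\int_{W_R}e^{N\Theta\mu}dx\leq C\ell_R^n,\qquad|\Theta\check c_M|\leq C\min\Big\{\sum_S|c_S|,\ L\max_S|c_S|\Big\}.
\end{equation}
\end{lem}

\begin{proof}
Let $\zeta=|x-y|+\delta(x)$ and $\ell=\ell_{R\wedge R'}$. Clearly $\zeta\leq C\ell$. Since $\delta(x),\delta(y)\leq\zeta$, we have $\ell_R,\ell_{R'}\leq N^2\zeta$. This proves the lower bound for $\zeta$ when one of the two cubes contains the other.

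Otherwise take $z\in X\cap R$ and $z'\in X\cap R'$ with $|x-z|\leq\ell_R$ and $|y-z'|\leq\ell_{R'}$. They lie in different children of $R\wedge R'$, so \eqref{sep} gives
$$\tfrac12N^{-5}\ell\leq|z-z'|\leq3N^2\zeta.$$
This proves the lower bound in general. By \eqref{G1} we have $K=\gamma^{-1}\log(\ell/\zeta)+O(1)$, and \eqref{dist} follows.

If $x\in B(z,\delta(z)/10)$, then $B(x,\delta(x)/8)\subset B(z,\delta(z)/4)$. By \eqref{small} and Lemma \ref{BMlem} with $\theta=1$,
$$\int_{B(z,\delta(z)/10)}e^{N\Theta\mu}dx\leq C\delta(z)^n.$$
By Vitali's lemma, $W_R$ is covered by such balls with centres $z\in W_R$ for which the balls $B(z,\delta(z)/50)$ are disjoint. Then $\sum\delta(z)^n\leq C\ell_R^n$, which gives the first part of \eqref{loc}. The second part follows from $\int\vartheta(x,y)\,dy\leq C\delta(x)^n$ and Lemma \ref{geo}(i),(ii).
\end{proof}

\subsection{The discrete Liouville equation}

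For a function $f$ on $\T$ let $(\cL f)_R=\alpha^{-1}\sum(f_R-f_{R'})$, where the sum runs over the parent and the children of $R$. Then $\sum_R(\cL f)_R=0$. For $S\neq O$ the flux out of $S$ is
$$\phi_S:=\sum_{R\subset S}(\cL f)_R=\alpha^{-1}(f_S-f_{S^+}).$$
Since $j(R\wedge R')$ is the number of cubes $S\ne O$ containing both $R$ and $R'$, we get
\begin{equation}\label{green}
\sum_{R'}\Gamma(R,R')(\cL f)_{R'}=f_R-f_O.
\end{equation}

Let $\mu_R=\mu(E_R)$, and let $\chi$ be the function on $\T$ equal to $1$ at $O$ and to $0$ elsewhere. For $\lambda\in[s,2s]$ consider the equation
\begin{equation}\label{treeeq}
p_R+\lambda\big((\cL v)_R+k\chi_R\big)=\mu_R,\qquad p_R=\ell_R^n\,e^{v_R}.
\end{equation}
It describes the critical points of a function of $v$ with positive definite Hessian. This function is coercive because $V(\lambda)=\mu(M)-k\lambda>0$. So there is a unique solution $v$, it is smooth in $\lambda$, and $\sum p_R=V(\lambda)$. A prime will denote $\partial_\lambda$. With $w=v+\lambda v'$ we have
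\begin{equation}\label{treeflow}
p'+\cL w+k\chi=0.
\end{equation}

\begin{lem}\label{disc}
We have $w\leq v+1$. For both $f=v$ and $f=w$,
$$|\phi_S|\leq CL,\qquad|(\cL f)_R|\leq CL,\qquad\sum_R|(\cL f)_R|\leq CN.$$
\end{lem}

\begin{proof}
\emph{Step 1.} Differentiating \eqref{treeeq}, we find that $\psi=1-\lambda v'$ satisfies
$$p_R\psi_R+\lambda(\cL\psi)_R=\mu_R\geq0.$$
At a minimum point of $\psi$ we have $\cL\psi\leq0$. Hence $\psi\geq0$, that is, $w\leq v+1$.

Set $F_R=\lambda^{-1}\ell_R^ne^{f_R}$. Then
\begin{equation}\label{super}
\cL f+k\chi\geq-F,\qquad\sum_RF_R\leq e\Lambda/s\leq N.
\end{equation}
For $f=v$ the first inequality follows from \eqref{treeeq}. For $f=w$ it follows from \eqref{treeflow}, because $\lambda p'=p(w-v)\leq pe^{w-v}$. As $\cL f$ has sum zero, \eqref{super} gives $\sum|\cL f|\leq CN$. The pointwise bound on $\cL f$ will follow from the bound on the fluxes.

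\emph{Step 2.} We bound $\phi_S$ from below for $S\neq O$. Let $\mathcal U$ be the connected component of $S$ in $\{R\subset S:f_R\leq f_S\}$. A cube outside $\mathcal U$ whose parent is in $\mathcal U$ has positive flux. So by \eqref{super} and Lemma \ref{geo}(iv),
$$\phi_S\geq\sum_{R\in\mathcal U}(\cL f)_R\geq-\sum_{R\in\mathcal U}F_R\geq-CLF_S.$$
We also have
\begin{equation}\label{ratio}
F_S=2^{-n}e^{\alpha\phi_S}F_{S^+}.
\end{equation}
If $\phi_S<0$, it follows that $|\phi_S|e^{\alpha|\phi_S|}\leq CLF_{S^+}\leq CLN$. Therefore, in all cases,
\begin{equation}\label{low}
\phi_S\geq-CLF_{S^+}\qquad\text{and}\qquad\phi_S\geq-CL.
\end{equation}

\emph{Step 3.} We bound $\phi_S$ from above. With the convention $\phi_O=k$, inequality \eqref{super} says that $\phi_R+F_R$ is at least the sum of the fluxes of the children of $R$. Taking $R=S^+$ and using \eqref{low} for the other children, we obtain
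$$\phi_{S^+}\geq\phi_S-CLF_{S^+}.$$
Let $S=S_0,S_1,\dots$ be the successive ancestors of $S$. Define $b$ by $2^ne^{-\alpha b}=N^{-3}$, so that $0<b\leq CL$. If $\phi_{S_0},\dots,\phi_{S_{i-1}}\geq b$, then \eqref{ratio} gives $F_{S_l}\leq N^{1-3l}$ for $l\leq i$. Hence
$$\phi_{S_i}\geq\phi_S-CL\sum_{l\geq1}N^{1-3l}\geq\phi_S-C_1.$$
If $\phi_S>b+C_1+|k|$, this continues by induction up to the root and gives $k=\phi_O>|k|$, which is absurd. So $\phi_S\leq CL$.
\end{proof}

\subsection{Comparison of the two potentials}

For a signed measure of total variation $N$, the bound \eqref{dist} on $K$ gives an error of size $NL$ in the potential. This is not integrable in time near zero. The next lemma gains a power of $N$ when the fluxes are small.

\begin{lem}\label{comp}
Let $\beta$ be a signed measure on $\Omega$ with a bounded density on each $W_S\times\{S\}$. Assume that for all $S\in\T$
\begin{equation}\label{hyp}
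|\beta|(\Omega)\leq CN,\qquad|\beta[S]|\leq CL,\qquad|\beta|(W_S\times\{S\})\leq CL.
\end{equation}
Then there are numbers $a_S$ with $a_O=0$ such that, for all $(x,R)\in\Omega$,
\begin{equation}\label{comp1}
\Big|\int_\Omega K(x,R;\cdot)\,d\beta-\sum_{S\supset R}a_S\Big|\leq CN^{1-2\ve},\qquad L\sum_Sa_S^2\leq CN^{2-4\ve}.
\end{equation}
Moreover, for $\varphi\in C^1(M)$,
\begin{equation}\label{comp2}
\Big|\int_M\varphi\,d\beta_M\Big|\leq CN^{1-\eta}\|\varphi\|_{C^1}.
\end{equation}
\end{lem}

\begin{proof}
Fix $(x,R)\in\Omega$. For $0\leq j\leq j(R)$ let $R_j$ be the cube of generation $j$ containing $R$. Put
$$\cS_j=\{(y,R')\in\Omega:R\wedge R'=R_j\},\qquad e_j(x,R)=\int_{\cS_j}K(x,R;\cdot)\,d\beta.$$
The sets $\cS_j$ form a partition of $\Omega$. The labels in $\cS_j$ are $R_j$ and the full subtrees of some of its children. On $\cS_j$ the function $\Gamma(R,\cdot)$ is constant. By \eqref{dist},
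\begin{equation}\label{e1}
|e_j(x,R)|\leq CL\,|\beta|(\cS_j).
\end{equation}

\emph{Step 1.} We claim that
\begin{equation}\label{e2}
|e_j(x,R)|\leq CN^{1-\eta}.
\end{equation}
Let $A=N^\eta\geq2$. Call a label $S$ of $\cS_j$ \emph{near} if $\dist(x,S)\leq A\ell_S$. The cube $R_j$ is near, and so is the parent of any other near label.

If $S$ is near and $y\in W_S$, then $|x-y|+\delta(x)\leq CA\ell_S$, because $S$ meets $X$ and $\ell_S\geq2^{-j_*}$. By \eqref{dist} it follows that $\ell_S\geq(CA)^{-1}N^{-8}2^{-j}$. So near labels occur in at most $CL$ generations, and there are at most $CLA^d$ of them. By \eqref{dist} and \eqref{hyp}, each contributes at most $CL^2$ to $e_j$.

The remaining labels form at most $CLA^d$ full subtrees, whose top cubes $S$ are not near. The points $y$ with label in such a subtree lie within distance $\ell_S$ of $S$, hence at distance at least $(A-1)\ell_S$ from $x$. The Lipschitz estimate \eqref{G2} holds in the second variable for both $G$ and $\vartheta$. Thus $K(x,R;\cdot)$ oscillates by at most $C/A$ over the subtree. The subtree therefore contributes at most $CL|\beta[S]|+CA^{-1}|\beta|[S]$. Altogether
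$$|e_j|\leq CL^3A^d+CN/A\leq CN^{1-\eta}.$$

The same argument proves \eqref{comp2}. Take $i$ with $A\leq2^i<2A$. Treat the labels of generation less than $i$ one by one, and group the others into subtrees with top cube of generation $i$. This gives the bound $C(LA^d+N/A)\|\varphi\|_{C^1}$.

\emph{Step 2.} Let $h=\lceil9\log_2N\rceil$. Suppose that $j+h\leq j(R)$, and let $S=R_{j+h}$ and $x'\in W_S$. The labelled points $(x,R)$ and $(x',S)$ define the same set $\cS_j$. We have
$$\delta(x),\delta(x')\leq N^{-9}2^{-j},\qquad|x-x'|\leq CN^{-9}2^{-j}.$$
By \eqref{dist}, every $(y,R')\in\cS_j$ satisfies $|x-y|,|x'-y|\geq\frac12N^{-8}2^{-j}$. In particular $\vartheta(x,y)=\vartheta(x',y)=0$, and \eqref{G2} yields
\begin{equation}\label{e3}
|e_j(x,R)-e_j(x',S)|\leq CN^{-1}|\beta|(\cS_j).
\end{equation}

\emph{Step 3.} Call $S\in\T$ \emph{heavy} if $|\beta|[S]>N^{1-\eta/2}$. Ancestors of heavy cubes are heavy. For each heavy $S$ with $j(S)\geq h$ choose $x_S\in W_S$ and put
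$$a_S=e_{j(S)-h}(x_S,S).$$
For all other cubes put $a_S=0$.

Given $(x,R)$, let $i$ be the largest index such that $R_i$ is heavy, with $i=-1$ if there is none. By \eqref{e1}, \eqref{e2} and \eqref{e3} respectively,
$$\sum_{j>i}|e_j|\leq CLN^{1-\eta/2},\qquad\sum_{i-h<j\leq i}|e_j|\leq CLN^{1-\eta},\qquad\sum_{j\leq i-h}|e_j-a_{R_{j+h}}|\leq C.$$
This proves the first inequality in \eqref{comp1}.

The minimal heavy cubes are disjoint, so there are at most $CN^{\eta/2}$ of them. Every heavy cube contains one. Along the chain of cubes containing a minimal heavy cube, \eqref{e1} gives $\sum|a_S|\leq CLN$. Together with \eqref{e2} this yields
$$L\sum_Sa_S^2\leq CL\cdot N^{\eta/2}\cdot LN\cdot N^{1-\eta}=CL^2N^{2-5\ve}\leq CN^{2-4\ve}.\qedhere$$
\end{proof}

We now transplant the solution of \eqref{treeeq} to $M$ by setting
$$Y=Y(\lambda)=\check p_M=\sum_Rp_R\frac{\one_{W_R}}{|W_R|}.$$
This is a bounded positive density of mass $V(\lambda)$, and it is smooth in $\lambda$.

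\begin{prop}\label{var}
Let $\lambda\in[s,2s]$, and let $\xi$ be either of the functions
$$\xi_1=\frac{\mu-Y}\lambda-q,\qquad\xi_2=-Y'-q.$$
Then for every smooth positive density $\rho$ of mass $V(\lambda)$,
$$\int_M(\rho-Y)(G\xi-\log\rho)\,dx\leq CN^{1-2\ve}\big(1+\|\rho-Y\|\big).$$
\end{prop}

\begin{proof}
\emph{Step 1.} If $\xi=\xi_1$, let $f=v$ and $\beta=\lambda^{-1}(\hat\mu-\check p)-k\check\chi$. If $\xi=\xi_2$, let $f=w$ and $\beta=\check c$ with $c=\cL w$. In both cases \eqref{treeeq} and \eqref{treeflow} give
$$\beta_\T=\cL f,\qquad\beta_M-\xi=q-k\check\chi_M=O(1).$$
By Lemmas \ref{geo}(iii) and \ref{disc} and by \eqref{treeeq}, we have $\mu_R/\lambda\leq C$ and $p_R/\lambda\leq CL$. Together with Lemma \ref{disc} this shows that $\beta$ satisfies \eqref{hyp}. By \eqref{loc} it also shows that
$$\gamma^{-1}|\Theta\beta_M|\leq N\Theta\mu+CL^2.$$
Combining \eqref{split}, \eqref{green} and \eqref{comp1}, we get for all $(x,R)\in\Omega$
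$$\Big|G\xi(x)-(f_R-f_O)-\sum_{S\supset R}a_S\Big|\leq N\Theta\mu(x)+CN^{1-2\ve}.$$
We integrate against $\sigma=\hat\rho-\check p$, which has total mass zero. Since $N\int Y\,\Theta\mu\leq C$ by \eqref{loc}, the result is
\begin{equation}\label{three}
\int_M(\rho-Y)G\xi\,dx\leq\int_M\rho\,(f\circ\pi+N\Theta\mu)\,dx-\sum_Rp_Rf_R+\sum_Sa_S\sigma[S]+CN^{1-2\ve}.
\end{equation}

\emph{Step 2.} By \eqref{loc} and $f\leq v+1$,
$$\int_Me^{f\circ\pi+N\Theta\mu}dx\leq C\sum_R\ell_R^ne^{f_R}\leq C.$$
By the inequality $ab\leq a\log a+e^b$, the first term on the right of \eqref{three} is at most $\Ent(\rho)+C$.

By Lemma \ref{geo}(ii), at each point at most $CL$ terms in the definition of $Y$ are nonzero. The convexity of $a\log a$ then gives
$$\Ent(Y)\leq\sum_Rp_R\log\frac{CLp_R}{|W_R|}\leq\sum_Rp_Rv_R+CL.$$
Also $\sum p_R(w_R-v_R)=\lambda\sum p_R'=-k\lambda$. Hence $-\sum p_Rf_R\leq-\Ent(Y)+CL$ in both cases.

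\emph{Step 3.} The kernel $G-\Gamma$ is symmetric. By \eqref{split}, \eqref{dist} and \eqref{loc} it is bounded below by $-C$, and $\iint(G-\Gamma)\,d\hat\rho\,d\check p\leq CL$. Therefore
$$\alpha\sum_{S\neq O}\sigma[S]^2=\iint\Gamma\,d\sigma\,d\sigma=\|\rho-Y\|^2-\iint(G-\Gamma)\,d\sigma\,d\sigma\leq\|\rho-Y\|^2+CL.$$
By \eqref{comp1} and the Cauchy--Schwarz inequality,
$$\sum_Sa_S\sigma[S]\leq CN^{1-2\ve}(1+\|\rho-Y\|).$$

We insert these bounds in \eqref{three}. To conclude, note that $\rho$ and $Y$ have the same mass, so $\int Y\log(Y/\rho)\geq0$. This means that $\Ent(\rho)-\Ent(Y)\leq\int(\rho-Y)\log\rho$.
\end{proof}

\subsection{Proof of Theorem \ref{key}}

First apply Proposition \ref{var} to $\xi_1$ and the density $J=J_\lambda\mu$. By \eqref{rep}, the function $G\xi_1-\log J$ equals $\lambda^{-1}G(J-Y)$ up to a constant. Hence $\|J-Y\|^2\leq Cs^{2\ve}(1+\|J-Y\|)$, and so
\begin{equation}\label{JY}
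\|J_\lambda\mu-Y(\lambda)\|\leq Cs^\ve\qquad\text{for }s\leq\lambda\leq2s.
\end{equation}

Next apply it to $\xi_2$ and the flow $\rho(\lambda)$. By \eqref{eq},
$$\frac12\frac d{d\lambda}\|\rho-Y\|^2=\int_M(\rho-Y)(G\xi_2-\log\rho)\,dx\leq Cs^{2\ve-1}(1+\|\rho-Y\|).$$
Thus the derivative of $(\|\rho-Y\|^2+s^{2\ve})^{1/2}$ is at most $Cs^{\ve-1}$. We integrate over $[s,2s]$ and use \eqref{JY} at both ends. For $D(\lambda)=\|\rho(\lambda)-J_\lambda\mu\|$ this gives
$$D(2s)\leq D(s)+Cs^\ve.$$
The tree no longer appears in this inequality, which holds for every $s\leq t/2$. Since $\mu$ is smooth and positive, $D(s)\to0$ as $s\to0$ by Lemma \ref{J}(i). Summing over $s=2^{-i}t$, $i\geq1$, we obtain $D(t)\leq Ct^\ve$. This is \eqref{key1}, because $\rho(t)$ and $J_t\mu$ have the same mass.

Finally take $s=t/2$ and $\lambda=t$. By \eqref{key1} and \eqref{JY} we have $\|\rho(t)-Y\|\leq Ct^\ve$. Moreover $\mu-Y=t(\beta_M+k\check\chi_M)$, where $\beta$ is the measure associated with $\xi_1$. So \eqref{comp2} gives
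$$\Big|\int_M\varphi(\mu-Y)\,dx\Big|\leq Ct^\eta\|\varphi\|_{C^1}.$$
Together with \eqref{dual} this proves \eqref{key2}.\qed

\section{Smoothing and classification of solutions}

\subsection{Proof of Theorem \ref{sharp}}

(i) After decreasing $r$, the hypothesis holds for the balls $B(x,r)$. Fix $t_1$ with $m/(n\gamma)<t_1<t_0$. By Lemma \ref{J}(ii) and \eqref{dual} we have $\|J_{t_1}\mu\|\leq C$. By \eqref{key1}, also $\|\rho(t_1)\|\leq C$. Now apply Proposition \ref{reg} on $[t_1,t]$ with $\tau=t_0-t_1$.

(ii) For large $i$, the measures $\mu_i$ and the time $t$ satisfy \eqref{adm} with a fixed $\Lambda$. By Lemma \ref{J}(iv) and \eqref{key1} we have $\|\rho_i(t)\|\to\infty$. The claim follows from \eqref{dual}.\qed

\subsection{Proof of Theorem \ref{main}}

\emph{Step 1: existence.} Let $\mu\neq0$ be nonatomic. Take any smooth positive densities $\mu_i\wto\mu$, and let $\rho_i$ be the corresponding solutions. By \eqref{unif} and Theorem \ref{sharp}(i), all space derivatives of $\log\rho_i$ are bounded on each compact subset of $M\times(0,T_\mu)$ for large $i$. The equation then bounds the time derivatives. So a subsequence converges in $C^\infty_{loc}$ to a solution $\rho$ on $(0,T_\mu)$. For small $t$, estimate \eqref{key2} passes to the limit with a fixed constant. Since the volumes are bounded, $\rho$ has initial measure $\mu$.

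\emph{Step 2: uniqueness.} Let $\rho$ and $\tilde\rho$ be solutions on $(0,T)$ with the same nonzero nonatomic initial measure. They have the same volume at each time. We apply \eqref{key1} to the smooth densities $\mu_i=\rho(1/i)$ and $\tilde\mu_i=\tilde\rho(1/i)$. For small $t$ and large $i$,
$$\|\rho(t+1/i)-\tilde\rho(t+1/i)\|\leq Ct^\ve+\|J_t\mu_i-J_t\tilde\mu_i\|,$$
with $C$ independent of $t$ and $i$. By Lemma \ref{J}(iii) the last term tends to zero as $i\to\infty$. Hence $\|\rho(t)-\tilde\rho(t)\|\leq Ct^\ve$. By \eqref{contr} the left side is nonincreasing in $t$, so it vanishes identically. This proves (i).

\emph{Step 3: continuous dependence.} By Step 2 the whole sequence in Step 1 converges. This is (ii) when the $\mu_i$ are smooth and positive. In general, fix a compact interval $I\subset(0,T_\mu)$, an integer $j$, and a metric for weak convergence. By the case just proved, for large $i$ there is a smooth positive $\mu_i'$ within $1/i$ of $\mu_i$ whose solution is within $1/i$ of that of $\mu_i$ in $C^j(M\times I)$. Since $\mu_i'\wto\mu$, statement (ii) follows.

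\emph{Step 4: the initial measure.} Let $\rho$ be any solution on $(0,T)$. Its volume is $V_0-kt$ for some $V_0\geq0$.

Suppose that $V_0>0$. By \eqref{key2}, for small $0<t'<t$,
$$\Big|\int_M\varphi\,(\rho(t)-\rho(t'))\,dx\Big|\leq C(t-t')^\ve\|\varphi\|_{C^{n/2}}.$$
Hence $\rho(t)$ converges weakly to a measure $\mu$ as $t\downarrow0$. If $\mu$ had an atom, Theorem \ref{sharp}(ii) with $\mu_i=\rho(1/i)$ would give $\|\rho(t+1/i)\|_{L^2}\to\infty$ for small $t>0$. This contradicts the smoothness of $\rho$.

Suppose that $V_0=0$. Then $k<0$ and the initial measure is zero. The density $\rho_*=J_10$ is the unique solution of $\rho_*+P\log\rho_*+q=0$. It defines the metric $g_*$, and $t\rho_*$ solves \eqref{eq}. For small $a>0$ the function $a^{-1}\rho(a(1+t))$ solves \eqref{eq} on $[0,t_0]$, where $t_0=2|k|/(n\gamma)$, and its initial volume is $|k|$. Theorem \ref{sharp}(i) with $m=|k|$ bounds it at time $t_0$, uniformly in $a$. Thus $\rho(t)\leq Ct$ for small $t$, and $\|\rho(t)-t\rho_*\|\to0$ as $t\downarrow0$. By \eqref{contr} we get $\rho=t\rho_*$. This proves (iii).\qed

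\appendix
\section{Appendix}

We prove Proposition \ref{reg}. The energy identities for $E$ and $Z$ below are those of \cite{Bre}. Put $u=\log\rho$.

\emph{Step 1.} We have
$$\frac12\frac d{dt}\|\rho\|^2=-\int_M(\rho-V)u\,dx-\int_M\rho\,Gq\,dx.$$
The last integral is bounded. The first one equals $\Ent(\rho)-V\bar u$. Since $\bar u\leq\log V$ and $\Ent(\rho)\geq-1$, it follows that
$$\sup_{[0,T]}\|\rho\|\leq C,\qquad\int_0^T\Ent(\rho)\,dt\leq C.$$
By \eqref{dual}, $V\bar u\geq-1-\|\rho\|[u]$. Hence $\|u\|_{H^{n/2}}\leq C(1+[u])$ and $|\int qu|\leq C(1+[u])$.

Let $E=\frac12[u]^2+\int qu$ and $Z=\int\rho\,u_t^2$. Then
$$\frac d{dt}\Ent(\rho)=-[u]^2-\int_Mqu\,dx-k\leq-\frac12[u]^2+C,\qquad\frac{dE}{dt}=-Z,$$
and $\frac14[u]^2-C\leq E\leq[u]^2+C$. There is a time in $(0,\tau/4)$ at which $\Ent(\rho)\leq C$, so $\int_{\tau/4}^T[u]^2dt\leq C$. Then there is a time in $(\tau/4,\tau/2)$ at which $E\leq C$. We conclude that
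$$\sup_{[\tau/2,T]}\|u\|_{H^{n/2}}\leq C,\qquad\int_{\tau/2}^TZ\,dt\leq C.$$

\emph{Step 2.} We work on $[\tau/2,T]$ and use the Trudinger inequality \cite{Fo} in the form
$$\|f\|_{L^p}\leq C\sqrt p\,\|f\|_{H^{n/2}},\qquad p\geq2.$$
It gives $\|\rho\|_{L^3}\leq C$. Differentiating $\rho u_t=-Pu-q$ in time, we find
$$\frac{dZ}{dt}=-2[u_t]^2-\int_M\rho\,u_t^3\,dx.$$
Let $B=(1+[u_t]^2)^{1/2}$. Since $\int\rho u_t=-k$, inequality \eqref{dual} bounds the mean of $u_t$ by $CB$. So $\|u_t\|_{H^{n/2}}\leq CB$, and $(\int\rho|u_t|^p)^{1/p}\leq C\sqrt p\,B$.

Let $p\geq6$ and $\theta=2/(p-2)\leq\frac12$. By the inequalities of H\"older and Young, and since $p^\theta\leq C$,
$$\int_M\rho|u_t|^3dx\leq(C\sqrt p\,B)^{1+\theta}Z^{1-\theta/2}\leq B^2+Cp\,(e+Z)^{2+2\theta}.$$
With $p=6\log(e+Z)$ we have $(e+Z)^{2\theta}\leq C$. Therefore
$$\frac d{dt}\log\log(e+Z)\leq C(e+Z).$$
We integrate from a time in $(\tau/2,3\tau/4)$ at which $Z\leq C$. This gives $Z\leq C$ on $[3\tau/4,T]$.

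\emph{Step 3.} On this interval
$$\|Pu+q\|_{L^{3/2}}\leq Z^{1/2}\|\rho\|_{L^3}^{1/2}\leq C.$$
So $u$ is bounded in $W^{n,3/2}(M)$, and hence in a H\"older space on $M$. Then $u_t$ is bounded in $L^2(M)$. By interpolation $u$ is H\"older continuous in space and time, with controlled norm. Thus $u_t+e^{-u}Pu=-e^{-u}q$ is a uniformly parabolic linear equation with H\"older coefficients. The interior Schauder estimates \cite{Ei}, applied repeatedly, bound all derivatives of $u$ on $M\times[\tau,T]$.\qed

\begin{thebibliography}{99}
\small

\bibitem{AB} D. G. Aronson, P. B\'enilan, \emph{R\'egularit\'e des solutions de l'\'equation des milieux poreux dans $\mathbb R^N$}, C. R. Acad. Sci. Paris \textbf{288} (1979), 103--105.

\bibitem{BC} P. B\'enilan, M. G. Crandall, \emph{Regularizing effects of homogeneous evolution equations}, in: Contributions to analysis and geometry, Johns Hopkins Univ. Press, 1981, 23--39.

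\bibitem{BL} Y. Bi, J. Li, \emph{The prescribed $Q$-curvature flow for arbitrary even dimension in a critical case}, arXiv:2106.03137.

\bibitem{Bre} S. Brendle, \emph{Global existence and convergence for a higher order flow in conformal geometry}, Ann. of Math. \textbf{158} (2003), 323--343.

\bibitem{Bz} H. Br\'ezis, \emph{Monotonicity methods in Hilbert spaces and some applications to nonlinear partial differential equations}, in: Contributions to nonlinear functional analysis, Academic Press, 1971, 101--156.

\bibitem{BM} H. Br\'ezis, F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations \textbf{16} (1991), 1223--1253.

\bibitem{CY} S.-Y. A. Chang, P. C. Yang, \emph{Extremal metrics of zeta function determinants on 4-manifolds}, Ann. of Math. \textbf{142} (1995), 171--212.

\bibitem{CX} X. Chen, X. Xu, \emph{$Q$-curvature flow on the standard sphere of even dimension}, J. Funct. Anal. \textbf{261} (2011), 934--980.

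\bibitem{DL} E. Di Nezza, C. H. Lu, \emph{Uniqueness and short time regularity of the weak K\"ahler--Ricci flow}, Adv. Math. \textbf{305} (2017), 953--993.

\bibitem{Ei} S. D. Eidelman, \emph{Parabolic systems}, North-Holland, 1969.

\bibitem{FR} A. Fardoun, R. Regbaoui, \emph{Compactness properties for geometric fourth order elliptic equations with application to the $Q$-curvature flow}, arXiv:1405.0024.

\bibitem{Fo} L. Fontana, \emph{Sharp borderline Sobolev inequalities on compact Riemannian manifolds}, Comment. Math. Helv. \textbf{68} (1993), 415--454.

\bibitem{GZ} V. Guedj, A. Zeriahi, \emph{Regularizing properties of the twisted K\"ahler--Ricci flow}, J. Reine Angew. Math. \textbf{729} (2017), 275--304.

\bibitem{HZ} W. He, Y. Zeng, \emph{The Calabi flow with rough initial data}, arXiv:1701.06943.

\bibitem{Hy} A. Hyder, \emph{Structure of conformal metrics on $\mathbb R^n$ with constant $Q$-curvature}, Differential Integral Equations \textbf{32} (2019), 423--454.

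\bibitem{Ka} J.-P. Kahane, \emph{Sur le chaos multiplicatif}, Ann. Sci. Math. Qu\'ebec \textbf{9} (1985), 105--150.

\bibitem{KL} H. Koch, T. Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. \textbf{16} (2012), 209--235.

\bibitem{Lin} C.-S. Lin, \emph{A classification of solutions of a conformally invariant fourth order equation in $\mathbb R^n$}, Comment. Math. Helv. \textbf{73} (1998), 206--231.

\bibitem{MS} A. Malchiodi, M. Struwe, \emph{$Q$-curvature flow on $S^4$}, J. Differential Geom. \textbf{73} (2006), 1--44.

\bibitem{MM} C. Mantegazza, L. Martinazzi, \emph{A note on quasilinear parabolic equations on manifolds}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{11} (2012), 857--874.

\bibitem{NTV} F. Nazarov, S. Treil, A. Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. \textbf{190} (2003), 151--239.

\bibitem{Nd} C. B. Ndiaye, \emph{Constant $Q$-curvature metrics in arbitrary dimension}, J. Funct. Anal. \textbf{251} (2007), 1--58.

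\bibitem{NZ} Q. A. Ng\^o, H. Zhang, \emph{Prescribed $Q$-curvature flow on closed manifolds of even dimension}, arXiv:1701.02247.

\bibitem{PT} L. T. Peachey, P. M. Topping, \emph{Two-dimensional expanding Ricci solitons}, preprint, 2023.

\bibitem{TY1} P. M. Topping, H. Yin, \emph{Sharp decay estimates for the logarithmic fast diffusion equation and the Ricci flow on surfaces}, arXiv:1512.04980.

\bibitem{TY2} P. M. Topping, H. Yin, \emph{Smoothing a measure on a Riemann surface using Ricci flow}, Ars Inveniendi Analytica (2024), Paper No. 4.

\bibitem{TY3} P. M. Topping, H. Yin, \emph{Uniqueness of Ricci flows from nonatomic Radon measures on Riemann surfaces}, arXiv:2306.08398.

\end{thebibliography}
\end{document}
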